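\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{table}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bw}{\bm{\omega}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\sq}{\sqrt{-1}}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Rm}{Rm}
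\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dvol}{dvol}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Id}{Id}

\begin{document}

\title[Torelli-type theorems without curvature assumptions]{Torelli-type theorems for complete hyperk\"ahler $4$-manifolds with quadratic volume growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We remove the finite energy hypothesis from the Torelli-type classification of hyperk\"ahler $4$-manifolds with quadratic volume growth, and we assume nothing about the topology. Every complete hyperk\"ahler $4$-manifold with less than cubic volume growth along some sequence of radii has curvature in $L^2$. The exponent $3$ is sharp. We also prove a coordinate-free Torelli theorem for ALG gravitational instantons of cone angle greater than $\pi$, with no restriction on the order. Together with the theorems of Chen--Viaclovsky--Zhang and Lee--Lin, this classifies all complete hyperk\"ahler $4$-manifolds with quadratic volume growth.
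\end{abstract}

\maketitle

\section{Introduction}

We first fix terminology. The $4$-manifold $X$ is always connected.

\begin{definition}
A \emph{hyperk\"ahler $4$-manifold} $(X,g,\bw)$ carries parallel orthogonal complex structures $I_1,I_2,I_3=I_1I_2$ with K\"ahler forms $\bw=(\omega_1,\omega_2,\omega_3)$. Its \emph{energy} is $\int_X|\Rm|^2$, and its \emph{periods} are the vectors $\bw[\gamma]=\int_\gamma\bw\in\RR^3$, $\gamma\in H_2(X;\ZZ)$. It is a \emph{gravitational instanton} if it is complete, non-compact, non-flat and of finite energy.
\end{definition}

\begin{definition}
Let $X$ be complete and non-compact, and fix $p\in X$. Write $V(x,R)=\Vol B_R(x)$ and $V(R)=V(p,R)$. We say that $X$ has \emph{quadratic volume growth} if $V(R)\asymp R^2$ for $R\geq1$, and that $X$ is \emph{parabolic} if $\int_1^\infty V(\sqrt t)^{-1}dt=\infty$.
\end{definition}

Extending work of Chen--Chen \cite{CCI}, Sun--Zhang \cite[Theorem 1.2]{SZ} showed that every gravitational instanton is asymptotic to a model of type ALE, ALF, ALG, ALG$^*$, ALH$^*$ or ALH. The volume growth exponents are $4,3,2,2,\frac43,1$, respectively. Torelli-type theorems for the types whose growth is not quadratic are in \cite{Kr,Min,CCII,CCIII,CJL}. In the quadratic case, Chen--Viaclovsky--Zhang \cite{CVZ} proved that ALG and ALG$^*$ gravitational instantons which have order $2$ in a common chart at infinity are determined by their periods. They also found all possible periods in the ALG case, and Lee--Lin \cite{LL} did so in the ALG$^*$ case.

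All these results require finite energy, which can fail \cite{AKL}. Finite energy follows from Euclidean volume growth \cite{CN}, and Ozuch \cite{Oz} recently proved that it is equivalent to $b_2(X)<\infty$. As far as we know, it has remained open whether a complete hyperk\"ahler $4$-manifold with quadratic, or even linear, volume growth can have infinite energy and infinite topology. We show that it cannot.

\subsection{Volume growth and finite energy}

The following is our main theorem. It has no hypothesis on curvature or on Betti numbers.

\begin{theorem}\label{t:main}
Let $(X,g,\bw)$ be a complete, non-compact, non-flat hyperk\"ahler $4$-manifold. The following are equivalent.
\begin{enumerate}
\item $\liminf_{R\to\infty}R^{-3}V(R)=0$.
\item $X$ is parabolic.
\item Some non-torsion class $F\in H_2(X;\ZZ)$ satisfies $F\cdot F=0$.
\item $X$ has finite energy and is of type \textup{ALG}, \textup{ALG}$^*$, \textup{ALH} or \textup{ALH}$^*$.
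\end{enumerate}
\end{theorem}

The flat examples are the products $\RR^k\times T^{4-k}$, so we obtain a gap theorem.

\begin{corollary}\label{c:gap}
A complete non-compact hyperk\"ahler $4$-manifold satisfies either $V(R)\asymp R^\alpha$ with $\alpha\in\{1,\frac43,2\}$, or $V(R)\geq cR^3$ for some $c>0$ and all $R\geq1$.
\end{corollary}

\begin{remark}\label{r:sharp}
Condition (1) is sharp. Take the Gibbons--Hawking metric with potential $U=1+\sum_{n\geq1}(2|x-x_n|)^{-1}$ on $\RR^3$, where $x_n=(2^n,0,0)$; see \cite{AKL,Hat}. It is complete. It has infinite energy, since it approaches the Taub--NUT metric near $x_n$. As $U\geq1$ is superharmonic, $V(R)\leq2\pi\int_{|x|<R}U\leq CU(0)R^3$ for $p$ over the origin.

Hattori \cite{Hat} realized every growth exponent in $(3,4)$. By Corollary \ref{c:gap}, the exponents that occur are therefore exactly $\{1,\frac43,2\}\cup[3,4]$.
\end{remark}

Theorem \ref{t:main} is proved in Sections \ref{s:heat}--\ref{s:volume}. The proof rests on an identity for the heat kernel, which produces a nonnegative potential for $|\Rm|^2$ up to a controlled error.

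\subsection{ALG gravitational instantons of arbitrary order}

An ALG model is a flat $T^2$-bundle over the end of a flat cone of angle $2\pi\beta$, with $I_1$-holomorphic fibers. A gravitational instanton is \emph{ALG of order} $\mathfrak n>0$ if, in some chart at infinity, its metric and triple differ from those of a model by tensors whose $j$th derivatives are $O(r^{-\mathfrak n-j})$ for all $j$. Order $2$ can be arranged when $\beta\leq\frac12$ \cite{CCII}. For the remaining values $\beta=\frac56,\frac34,\frac23$ it cannot in general, and the periods do not determine the metric \cite[Theorem 1.7]{CCIII}.

In these three cases $k=b_2(X)$ equals $1,2,3$, respectively. Let $F$ denote the class of a torus fiber.

\begin{definition}
A \emph{marking} is an ordered basis $\gamma_1,\dots,\gamma_k$ of $H_2(X;\ZZ)$ such that $\sum\gamma_i=F$, $\omega_1[\gamma_i]\geq0$, and $\gamma_i\cdot\gamma_i=-2$ if $k>1$. The \emph{period domain} $\cP_k$ is the set of $k$-tuples of vectors in $[0,\infty)\times\RR^2$ whose sum lies in $(0,\infty)\times\{0\}$ and which have no vanishing nonempty partial sum.
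\end{definition}

Markings always exist. In Section \ref{s:models} we attach to each marked space a number $\fc\in\CC$, read off from a normal form of its elliptic fibration.

\begin{theorem}[ALG Torelli theorem in arbitrary order]\label{t:ALG}
Let $\beta\in\{\frac56,\frac34,\frac23\}$. The map
\[
(X,g,\bw,\gamma_1,\dots,\gamma_k)\longmapsto\big(\bw[\gamma_1],\dots,\bw[\gamma_k];\ \fc\big)
\]
is a bijection from the isomorphism classes of marked \textup{ALG} gravitational instantons of cone angle $2\pi\beta$, of any order, onto $\cP_k\times\CC$.
\end{theorem}

The existence of an extra complex parameter is known. Chen--Viaclovsky \cite{CV} placed each such space in a family with two real parameters and constant periods. Cao \cite{Cao} realized these families as Hitchin moduli spaces, recovering the parameters from a K\"ahler potential in a common chart at infinity. Theorem \ref{t:ALG} adds a necessary and sufficient criterion for isomorphism which involves no chart. Its proof, in Sections \ref{s:models}--\ref{s:period}, does not use K3 surfaces.

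\subsection{Quadratic volume growth}

As in \cite{CVZ}, let $\cM_{\beta,\tau,L}$ and $\cM_{\nu,\kappa_0,L}$ be the sets of ALG and ALG$^*$ structures on a fixed manifold which have order $2$, in a fixed chart, with respect to the model with the indicated parameters. A triple of classes in $H^2(X;\RR)$ is \emph{admissible} if it agrees with the model triple on the torus fiber and is nonzero on every integral class of square $-2$.

\begin{theorem}[Torelli theorem for quadratic volume growth]\label{t:quadratic}
Let $(X,g,\bw)$ be any complete non-flat hyperk\"ahler $4$-manifold with quadratic volume growth. After a hyperk\"ahler rotation, one of the following holds.
\begin{enumerate}
\item $X$ is isomorphic to a member of some $\cM_{\nu,\kappa_0,L}$ with $1\leq\nu\leq4$, or of some $\cM_{\beta,\tau,L}$ with $\beta\leq\frac12$. The periods identify each of these sets, modulo isomorphisms acting trivially on $H^2$, with the set of admissible triples.
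\item $X$ is \textup{ALG} with $\beta>\frac12$, and is determined by its periods and $\fc$ as in Theorem \ref{t:ALG}.
\end{enumerate}
\end{theorem}

The second sentence of (1) is due to \cite{CVZ,LL}. The new assertion is that the list is complete under the volume hypothesis alone.

\section{The heat kernel and the energy}\label{s:heat}

In Sections \ref{s:heat}--\ref{s:volume}, $(X,g,\bw)$ is a complete non-compact hyperk\"ahler $4$-manifold. In this section $C$ denotes universal constants.

\subsection{An identity on the diagonal}

Let $\Delta=\Div\nabla$ and $\Delta_H=dd^*+d^*d$. Let $H_t(x,y)$ be the kernel of $P_t=e^{t\Delta}$, and put $h_t(x)=H_t(x,x)$. Let $h^1_t(x)$ be the trace at $(x,x)$ of the kernel of $e^{-t\Delta_H}$ on $1$-forms. This operator is positive, so $h^1_t\geq0$. Since $g$ is Ricci-flat, the estimates of Li--Yau \cite{LY} and Cheeger--Yau \cite{ChY} give
\begin{equation}\label{e:LY}
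\frac{e^{-d(x,y)^2/3t}}{C\,V(x,\sqrt t)}\leq H_t(x,y)\leq\frac{C\,e^{-d(x,y)^2/5t}}{V(x,\sqrt t)},\qquad h_t\geq(4\pi t)^{-2}.
\end{equation}
With $|\Rm|^2=R_{ijkl}R_{ijkl}$, the short-time expansions \cite[Section 4.1]{Gil} are
\begin{equation}\label{e:exp}
(4\pi t)^2h_t=1+\frac{t^2}{180}|\Rm|^2+O(t^3),\qquad
(4\pi t)^2h^1_t=4-\frac{11t^2}{180}|\Rm|^2+O(t^3).
\end{equation}
By finite propagation speed, they hold locally uniformly on a complete manifold.

The next identity is a pointwise form of the McKean--Singer cancellation \cite{MS}. The underlying idea, that propagators on a self-dual background reduce to the scalar one, comes from physics \cite{BCCL,HP}.

\begin{proposition}\label{p:identity}
For all $t>0$, we have $\Delta h_t=\partial_t\big(2h_t-\tfrac12h^1_t\big)$.
\end{proposition}

\begin{proof}
For a function $f$, set $\mathscr D_0f=df$ and $\mathscr D_af=d^*(f\omega_a)=-*(df\wedge\omega_a)$ for $a=1,2,3$. Then $\mathscr D_a=J_a\circ d$, where $J_a$ is a pointwise isometry of $T^*X$. For a $1$-form $\eta$ and $a\geq1$, we have $\mathscr D_a^*\eta=\langle d\eta,\omega_a\rangle$. The $\omega_a$ form an orthogonal frame of $\Lambda^+$ with $|\omega_a|^2=2$, so
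\[
\sum_{a=0}^3\mathscr D_a\mathscr D_a^*\eta=dd^*\eta+d^*(d\eta+*d\eta)=\Delta_H\eta .
\]
By completeness, $e^{-t\Delta_H}$ commutes with $d$ and $d^*$ on compactly supported forms. Also $\Delta_H(f\omega_a)=-(\Delta f)\omega_a$. Hence $\mathscr D_a^*e^{-t\Delta_H}=P_t\mathscr D_a^*$, and on compactly supported $1$-forms
\[
-\partial_te^{-t\Delta_H}=\sum_{a=0}^3\mathscr D_aP_t\mathscr D_a^*=\sum_{a=0}^3J_a\,(dP_td^*)\,J_a^{-1}.
\]
The kernel of $dP_td^*$ is $d_xd_yH_t(x,y)$. If $q_t$ is its trace on the diagonal, we get $-\partial_th^1_t=4q_t$. The chain rule gives $\Delta h_t=2\partial_th_t+2q_t$, and the identity follows.
\end{proof}

Define
\[
\fe=\frac{|\Rm|^2}{384\pi^2},\qquad m_T=\int_0^T\big(h_t-(4\pi t)^{-2}\big)\,dt .
\]
By \eqref{e:LY} and \eqref{e:exp}, $m_T$ is continuous, nonnegative and nondecreasing in $T$. By \eqref{e:exp}, $2h_t-\frac12h_t^1\to\fe$ locally uniformly as $t\to0$. Integrating Proposition \ref{p:identity} in $t$ gives
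\begin{equation}\label{e:mass}
-\Delta m_T=\fe-2h_T+\tfrac12h^1_T\geq\fe-2h_T
\end{equation}
in the sense of distributions. In particular $m_T$ is smooth.

\subsection{Consequences for volume growth}

\begin{lemma}\label{l:Duhamel}
For $0<T'\leq T$,
\[
P_{T'}m_T(p)+\int_0^{T'}P_s\fe(p)\,ds\leq m_T(p)+\frac{CT'}{V(\sqrt T)}.
\]
\end{lemma}

\begin{proof}
Let $P^U_s$ be the Dirichlet heat semigroup of a smooth bounded domain $U\ni p$. The function $P^U_sm_T+\int_0^sP^U_\sigma(\fe-2h_T)\,d\sigma$ solves the heat equation with source $\fe-2h_T$, initial value $m_T$ and boundary value $0$. By \eqref{e:mass}, the bound $m_T\geq0$ and the maximum principle, it is at most $m_T$. Exhausting $X$ gives the asserted inequality with last term $2\int_0^{T'}P_sh_T(p)\,ds$.

By \eqref{e:LY} and Bishop--Gromov,
\[
h_T(y)\leq C\big(1+d(p,y)/\sqrt T\big)^4\,V(\sqrt T)^{-1}.
\]
The Gaussian upper bound then gives $P_sh_T(p)\leq C/V(\sqrt T)$ for $s\leq T$.
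\end{proof}

\begin{proposition}\label{p:parabolic}
If $X$ is parabolic, then $X$ has finite energy.
\end{proposition}

\begin{proof}
Put $\Lambda(T)=\int_1^TV(\sqrt t)^{-1}dt$. For $T\geq2$ we have $m_T(p)\leq m_1(p)+C\Lambda(T)$ and $T/V(\sqrt T)\leq2\Lambda(T)$. Fix $R\geq1$. For $s\geq R^2$, \eqref{e:LY} gives $\int_{B_R(p)}\fe\leq CV(\sqrt s)\,P_s\fe(p)$. So Lemma \ref{l:Duhamel} with $T'=T$ yields
\[
\big(\Lambda(T)-\Lambda(R^2)\big)\int_{B_R(p)}\fe\leq Cm_1(p)+C\Lambda(T).
\]
Divide by $\Lambda(T)$ and let $T\to\infty$. We get $\int_{B_R(p)}\fe\leq C$ for every $R$.
\end{proof}

In the opposite case, $X$ is on average non-collapsed at unit scale.

\begin{proposition}\label{p:cover}
If $X$ is not parabolic, then there is a constant $C_X$ such that, for all $R\geq1$, the ball $B_R(p)$ is covered by at most $C_XV(R)$ unit balls.
\end{proposition}

\begin{proof}
By \eqref{e:LY}, $M=\sup_Tm_T(p)$ is finite. Apply Lemma \ref{l:Duhamel} with $T'=4R^2$, use $m_2\leq m_T$, and let $T\to\infty$. This gives $P_{4R^2}m_2(p)\leq M$, hence $\int_{B_{2R}(p)}m_2\leq CMV(R)$. Also
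\[
m_2(y)+1\geq\int_1^2h_t(y)\,dt\geq C^{-1}V(y,1)^{-1}.
\]
Therefore
\[
\int_{B_{2R}(p)}V(y,1)^{-1}\dvol(y)\leq C(1+M)V(R).
\]
Take a maximal $1$-separated subset of $B_R(p)$. The balls of radius $\frac12$ about its points are disjoint. By Bishop--Gromov, each contributes at least $3^{-4}$ to this integral.
\end{proof}

\section{Homology classes of square zero}\label{s:null}

\begin{proposition}\label{p:null}
If $X$ is not parabolic, then every $F\in H_2(X;\ZZ)$ with $F\cdot F=0$ is torsion.
\end{proposition}

\begin{proof}
The Poincar\'e dual of $F$ in $H^2_c(X;\ZZ)$ is the Chern class of a Hermitian line bundle trivialized outside a compact set $K$. Choose a unitary connection $\nabla^0$ which is trivial outside $K$, and write its curvature as $-2\pi\sq\,\alpha$. Then $\alpha$ is closed, is supported in $K$, and satisfies $\int_X\alpha\wedge\alpha=0$. We will show that $\alpha$ has a compactly supported primitive. Write $r=d(p,\cdot)$.

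\smallskip\noindent\emph{Step 1: a primitive of size $o(r^{-1})$.}
By \eqref{e:LY}, the Green function $G=\int_0^\infty H_t\,dt$ exists, and $G(x,y)\to0$ as $x\to\infty$, uniformly for $y\in K$. Write $\alpha^+=\sum f_a\omega_a$, and set
\[
\phi_a=2\int_XG(\cdot,y)f_a(y)\dvol(y),\qquad\eta=d^*\Big(\sum\phi_a\omega_a\Big).
\]
On self-dual forms $\Delta_H=2d^+d^*$, so $d^+\eta=\alpha^+$. Each $\phi_a$ is harmonic outside $K$ and tends to $0$ at infinity. The gradient estimate \cite{CY} gives $|\eta|=o(r^{-1})$. Moreover $\eta\in L^2$: the function $\phi_a$ is the limit of Dirichlet solutions $\phi_a^U$ on bounded domains, and $\int|\nabla\phi_a^U|^2=2\int f_a\phi_a^U$ stays bounded.

For large $R$, let $\chi_R$ be a cutoff equal to $1$ on $B_R(p)$, such that $|d\chi_R|\leq C/R$ and $d\chi_R$ has compact support in $A_R=\{R<r<2R\}$. The form $\alpha_R=\alpha-d(\chi_R\eta)$ satisfies $\int\alpha_R\wedge\alpha_R=0$ by Stokes' theorem. Hence
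\[
\|\alpha_R^-\|_{L^2}=\|\alpha_R^+\|_{L^2}=\|(d\chi_R\wedge\eta)^+\|_{L^2}\longrightarrow0 .
\]
It follows that $\alpha=d\eta$.

\smallskip\noindent\emph{Step 2: rationality.}
The connection $\nabla^0+2\pi\sq\,\eta$ is flat. Let $\rho:\pi_1(X,p)\to U(1)$ be its holonomy. On a loop $\ell\subset X\setminus K$ it equals $\exp(-2\pi\sq\int_\ell\eta)$.

Let $(\tilde X,\tilde p)$ be the universal cover. By Bishop--Gromov there is a universal $N$ such that, among any $N+1$ points of $B_{2R}(\tilde p)$, two are less than $R/2$ apart. Fix $\gamma\in\pi_1(X,p)$. Choose $x$ with $r(x)=R$, and a lift $\tilde x$ with $d(\tilde p,\tilde x)=R$. For large $R$, the points $\tilde x,\gamma\tilde x,\dots,\gamma^N\tilde x$ lie in $B_{2R}(\tilde p)$. So $d(\tilde x,\gamma^n\tilde x)<R/2$ for some $1\leq n\leq N$.

Thus $\gamma^n$ is freely homotopic to a loop of length less than $R/2$ in $\{r>R/2\}$. Step 1 gives $\rho(\gamma)^n=1+o(1)$ as $R\to\infty$, and so $\rho(\gamma)^{N!}=1$. Since $\gamma$ was arbitrary, $N!\,\eta$ has integral periods on $X\setminus K$. Hence there is a map $\Theta:X\setminus K\to\RR/\ZZ$ with $d\Theta=N!\,\eta$.

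\smallskip\noindent\emph{Step 3: exactness.}
The annulus $A_R$ is covered by at most $N$ balls of radius $R/2$ centered in $A_R$. On each of them $\Theta$ has oscillation $o(1)$. For large $R$, the map $\Theta|_{A_R}$ is therefore not surjective, so $\eta=d\psi$ on $A_R$ for a real function $\psi$. Then $\alpha=d(\chi_R\eta+\psi\,d\chi_R)$. Thus $F$ vanishes in $H_2(X;\RR)$.
\end{proof}

\begin{corollary}\label{c:proper}
Suppose $X$ is not parabolic. Let $\Pi:U\to\Sigma$ be a smooth proper map from an open subset of $X$ to an oriented surface, and let $\sigma$ be a compactly supported $2$-form on $\Sigma$. Then $\int_U\Pi^*\sigma\wedge\omega_a=0$ for $a=1,2,3$.
\end{corollary}

\begin{proof}
A regular fiber is a closed oriented surface with trivial normal bundle. Its periods vanish by Proposition \ref{p:null}. Now apply Sard's theorem and the coarea formula.
\end{proof}

\section{Metric geometry and volume growth}\label{s:volume}

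In this section we show that non-parabolicity forces at least cubic volume growth. No curvature bound is available, so we work with Ricci limit spaces.

\subsection{Rescaled limits}

A \emph{rescaled limit} of $X$ is a pointed measured Gromov--Hausdorff limit $(Y,y,\mu)$ of a sequence $(X,r_j^{-2}g,x_j,\mu_j)$. Here $r_j>0$ and $x_j\in X$ are arbitrary, and $\mu_j$ is the volume normalized so that the unit ball about $x_j$ has mass $1$. Balls, derivatives and K\"ahler forms refer to the rescaled metrics. We use the following standard facts.

\begin{enumerate}
\item[(F1)] Some point of $Y$ has tangent cone $\RR^k$ with $1\leq k\leq4$ \cite{CC97}. By a diagonal argument, this $\RR^k$ is also a rescaled limit.

\item[(F2)] A line in $Y$ induces a splitting $(Y,\mu)=(\RR\times Z,dt\otimes\mu_Z)$, with Laplacian $\partial_t^2+\Delta_Z$. The factor $Z$ is an $\mathrm{RCD}(0,3)$ space \cite{CC96,Gig}. If $Z$ is compact, then $\Delta_Z$ has discrete spectrum and Lipschitz eigenfunctions.

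\item[(F3)] If $Y=\RR^k\times Z$, there are harmonic maps $b_j:B_{R_j}(x_j)\to\RR^k$, with $R_j\to\infty$, which converge locally uniformly to the projection. Let $Q_j$ be the Gram matrix of the gradients of the components of $b_j$. On each fixed ball, $|\nabla b_j|$ is eventually bounded by a universal constant, and $\int(|\nabla^2b_j|^2+|Q_j-\Id|)\,d\mu_j\to0$ \cite{CC96,CN}.

\item[(F4)] A sequence of functions bounded in $W^{1,2}_{\loc}$ subconverges strongly in $L^2_{\loc}$. The limit is constant if the gradients tend to $0$ in $L^2_{\loc}$. If two such convergent sequences have Laplacians bounded in $L^2_{\loc}$, then the inner products of their gradients converge in $L^1_{\loc}$ to that of the limits \cite{AH}. The heat kernels converge locally uniformly \cite{AHT}.
\end{enumerate}

We also use the pointwise identities
\begin{equation}\label{e:bracket}
df\wedge df'\wedge\omega_a=\langle I_a\nabla f,\nabla f'\rangle\dvol,\qquad
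\langle v,v'\rangle^2+\sum_{a=1}^3\langle I_av,v'\rangle^2=|v|^2|v'|^2 .
\end{equation}

\subsection{Exclusion of low-dimensional limits}

Throughout this subsection, $X$ is not parabolic.

\begin{lemma}\label{l:R2}
The plane $\RR^2$ is not a rescaled limit of $X$.
\end{lemma}

\begin{proof}
Suppose it is, and take $b_j=(b_j^1,b_j^2)$ from (F3). The functions $f_{a,j}=\langle I_a\nabla b_j^1,\nabla b_j^2\rangle$ are locally bounded, and their gradients tend to $0$ in $L^2_{\loc}$. So they subconverge to constants $c_a$. By \eqref{e:bracket}, $\sum c_a^2=1$.

For large $j$, the map $b_j$ is proper from $\{|b_j|<1\}\cap B_3(x_j)$ to the unit disc. Let $\chi\geq0$ be a nonzero test function on the disc. Corollary \ref{c:proper} and \eqref{e:bracket} give $\int_{B_3(x_j)}\chi(b_j)f_{a,j}\,d\mu_j=0$. Hence every $c_a$ vanishes, a contradiction.
\end{proof}

The use of almost parallel divergence-free fields in the next lemma, and the choice of scale in Lemma \ref{l:R1}, are in the spirit of Kapovitch--Wilking \cite{KW}.

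\begin{lemma}\label{l:cyl}
No rescaled limit of $X$ has the form $\RR\times Z$ with $Z$ compact and not a point.
\end{lemma}

\begin{proof}
Suppose there is such a limit. We will construct a proper map to a cylinder which violates Corollary \ref{c:proper}.

Take $b_j$ from (F3) with $k=1$. Suppressing the index $j$, put $v_0=\nabla b_j$ and $v_a=I_av_0$. These four fields are divergence-free, and $\nabla^*\nabla v_a=0$ by Bochner's formula. Moreover $|v_a|\to1$ and $\nabla v_a\to0$ in $L^2_{\loc}$.

For $\chi\in C_c^\infty(\RR)$, let $\chi_j$ be $\chi(b_j)$ on a fixed large ball, extended by zero. Since $Z$ is compact, $\chi_j$ is smooth and compactly supported for large $j$. As $v_ab_j=0$ for $a\geq1$, every smooth function $\psi$ satisfies
\begin{equation}\label{e:parts}
\int\chi_j\,(v_a\psi)\,d\mu_j=0,\qquad a=1,2,3.
\end{equation}

\smallskip\noindent\emph{Step 1: approximate eigenfunctions.}
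Let $-\Delta_Z\phi=\lambda'\phi$, and regard $\phi$ as a function on $\RR\times Z$. Pull it back by Gromov--Hausdorff approximations to uniformly bounded functions $\tilde\phi_j$, and set $\phi_j=e^{\lambda'}P_1\tilde\phi_j$.

By (F4) and \eqref{e:LY}, $P_s\tilde\phi_j\to e^{-\lambda's}\phi$ locally uniformly for each $s>0$. For $s$ near $1$, the gradients and second time derivatives of $P_s\tilde\phi_j$ are uniformly bounded \cite{LY,SC}. So the first time derivatives converge too. Thus $|\nabla\phi_j|$ is uniformly bounded, and
\[
\phi_j\to\phi,\qquad\Delta\phi_j+\lambda'\phi_j\to0\qquad\text{locally uniformly.}
\]
The integrated Bochner formula bounds $\nabla^2\phi_j$ in $L^2_{\loc}$. By (F4), $v_0\phi_j\to\partial_t\phi=0$ in $L^1_{\loc}$, hence in $L^2_{\loc}$ by boundedness.

\smallskip\noindent\emph{Step 2: the fields act on the first eigenspace.}
Let $\lambda$ be the first positive eigenvalue of $Z$, and let $E$ be its eigenspace. Fix $f\in E$ and $a\in\{1,2,3\}$. The functions $w_j=v_af_j$ are bounded in $W^{1,2}_{\loc}$. They subconverge in $L^2_{\loc}$ to a bounded function $w$ on $\RR\times Z$. We claim that $w\in E$.

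Ricci-flatness gives $\Delta w_j=v_a(\Delta f_j)+2\langle\nabla v_a,\nabla^2f_j\rangle$. Let $\phi$ be as in Step 1, and put $\psi_j=\chi_j\phi_j$. Then
\[
\int w_j(\Delta+\lambda)\psi_j\,d\mu_j=\int\Big(2\psi_j\langle\nabla v_a,\nabla^2f_j\rangle-(\Delta f_j+\lambda f_j)\,v_a\psi_j\Big)d\mu_j\longrightarrow0 .
\]
On the other hand, in $L^2$,
\[
\Delta\psi_j=\chi''(b_j)|v_0|^2\phi_j+2\chi'(b_j)\,v_0\phi_j+\chi_j\Delta\phi_j\longrightarrow(\chi''-\lambda'\chi)\phi .
\]
So the bounded function $\bar w(t)=\int_Zw(t,\cdot)\phi\,d\mu_Z$ solves $\bar w''=(\lambda'-\lambda)\bar w$ on $\RR$. It vanishes if $\lambda'>\lambda$, and it is constant if $\lambda'=\lambda$. If $\lambda'=0$, it vanishes by \eqref{e:parts}. This proves the claim.

After passing to a subsequence, we obtain linear maps $A_a:E\to E$ with $v_af_j\to A_af$ in $L^2_{\loc}$ for all $f\in E$.

\smallskip\noindent\emph{Step 3: a common eigenvector.}
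Let $f,f'\in E$. Taking $\psi=f_jf'_j$ in \eqref{e:parts} shows that each $A_a$ is skew-symmetric in $L^2(Z)$. For $a,c\geq1$, \eqref{e:parts} also gives
\[
\int\chi_j\big(v_af_j\cdot v_cf'_j-v_cf_j\cdot v_af'_j\big)\,d\mu_j=\int\chi_jf'_j\,[v_a,v_c]f_j\,d\mu_j\longrightarrow0 .
\]
Hence the $A_a$ commute. Choose $0\neq f\in E\otimes\CC$ with $A_af=\sq\,k_af$ and $k_a\in\RR$.

Then $v_a|f_j|^2\to0$ in $L^2_{\loc}$ for $a=0,\dots,3$. By \eqref{e:bracket}, $\nabla|f_j|^2\to0$ in $L^2_{\loc}$. So $|f|$ is constant, and we may take $|f|=1$. If all $k_a$ vanished, the same argument would make $f$ constant, which is impossible because $\lambda>0$. So $k_a\neq0$ for some $a$.

\smallskip\noindent\emph{Step 4: the contradiction.}
For large $j$, the circle-valued function $\vartheta_j=\arg f_j$ is defined on a fixed large ball. The map $(b_j,\vartheta_j)$ is proper from the part of this ball where $|b_j|<1$ to $(-1,1)\times S^1$. Let $\chi\geq0$ be a nonzero test function on $(-1,1)$. Corollary \ref{c:proper} and \eqref{e:bracket} give $\int\chi_j\,v_a\vartheta_j\,d\mu_j=0$. But $v_a\vartheta_j=\operatorname{Im}(v_af_j/f_j)\to k_a\neq0$ in $L^2_{\loc}$.
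\end{proof}

\begin{lemma}\label{l:R1}
The line $\RR$ is not a rescaled limit of $X$.
\end{lemma}

\begin{proof}
Suppose $(X,r_j^{-2}g,x_j)\to\RR$. Choose minimizing segments $\sigma_j$ converging to the whole line. After moving $x_j$ slightly, we may assume $x_j\in\sigma_j$. In the metric $g$, define
\[
\delta_j(s)=s^{-1}\max\{d(x,\sigma_j):d(x,x_j)\leq s\}.
\]
This function is continuous and tends to $1$ as $s\to0$, while $\delta_j(r_j)\to0$. So for large $j$ there is $s_j<r_j$ with $\delta_j(s_j)=\frac12$.

In a subsequential limit of $(X,s_j^{-2}g,x_j)$, the segments converge to a line. By (F2), the limit is $\RR\times Z$, with the line equal to $\RR\times\{z_0\}$. The choice of $s_j$ gives $\sup_Zd(z_0,\cdot)=\frac12$. This contradicts Lemma \ref{l:cyl}.
\end{proof}

\subsection{The cubic lower bound}

\begin{proposition}\label{p:cubic}
If $X$ is not parabolic, then $\liminf_{R\to\infty}R^{-3}V(R)>0$.
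\end{proposition}

\begin{proof}
Suppose $R_j^{-3}V(R_j)\to0$ with $R_j\to\infty$, and pass to a limit $Y$ of $(X,R_j^{-2}g,p)$. By (F1) and Lemmas \ref{l:R2} and \ref{l:R1}, some $y\in Y$ has tangent cone $\RR^3$ or $\RR^4$. Choose $x_j\to y$, and fix a small universal $\delta>0$.

By (F3), there is $\varrho>0$ such that the following holds for all large $j$. In the metric $(\varrho R_j)^{-2}g$, with normalized volume $\mu_j$, there is a harmonic map $b=(b^1,b^2,b^3):B_2(x_j)\to\RR^3$ whose Gram matrix $Q$ satisfies
\[
|\nabla b|\leq C,\qquad\int_{B_2(x_j)}\big(|\nabla^2b|^2+|Q-\Id|\big)\,d\mu_j\leq\delta .
\]

We claim that $b(\bar B_1(x_j))$ has Lebesgue measure at least $C^{-1}$; compare \cite[Section 2]{CCT}. Let $0\leq\chi\leq1$ be supported in $B_1(x_j)$ and equal to $1$ on $B_{1/2}(x_j)$, with $|\nabla\chi|\leq C$. For small $\delta$, the measure $\mathfrak m=b_*(\chi\det Q\,\mu_j)$ has mass at least $2^{-5}$.

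The vector fields $\xi_i=\chi\sum_l(\operatorname{adj}Q)_{il}\nabla b^l$ satisfy $\xi_ib^l=\delta_{il}\,\chi\det Q$ and $|\Div\xi_i|\leq C(1+|\nabla^2b|)$. So for $\psi\in C_c^\infty(\RR^3)$,
\[
\Big|\int\partial_i\psi\,d\mathfrak m\Big|=\Big|\int(\psi\circ b)\Div\xi_i\,d\mu_j\Big|\leq C\sup|\psi| .
\]
By the Sobolev inequality for functions of bounded variation, $\mathfrak m$ has a density of $L^{3/2}$-norm at most $C$. H\"older's inequality proves the claim.

In the metric $g$, the ball $\bar B_{\varrho R_j}(x_j)$ lies in $B_{AR_j}(p)$ for some fixed $A\geq1$. By Proposition \ref{p:cover}, it is covered by at most $C_XA^4V(R_j)$ unit balls. The map $b$ sends each unit ball that meets it into a ball of radius $C/(\varrho R_j)$. Therefore
\[
1\leq C\,C_XA^4\,V(R_j)\,(\varrho R_j)^{-3},
\]
which is false for large $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Proposition \ref{p:cubic} gives (1)$\Rightarrow$(2), and Proposition \ref{p:null} gives (3)$\Rightarrow$(2). If (2) holds, then $X$ has finite energy by Proposition \ref{p:parabolic}. So $X$ is of one of the six types in \cite[Theorem 1.2]{SZ}. ALE and ALF spaces are not parabolic, which proves (4).

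Assume (4). Then $V(R)=O(R^2)$, which gives (1). Each of the four models contains, arbitrarily far out, tori with trivial normal bundle which are holomorphic for one of its complex structures. The corresponding K\"ahler form of $X$ is positive on a sufficiently distant torus. This gives (3).
\end{proof}

\section{The model elliptic surfaces}\label{s:models}

From now on, $X$ is an ALG gravitational instanton of any order with $\beta>\frac12$. We use the complex structure $I_1$ and write $\Omega=\omega_2+\sq\,\omega_3$. We need two results of Chen--Chen. The second extends a construction of Hein \cite{Hein}.

\begin{enumerate}
\item[(C1)] There is a rational elliptic surface $u:S\to\PP^1$ with a section such that $X=S\setminus D$. Here $D=u^{-1}(\infty)$ has the type given in Table \ref{table}, and $\Omega$ is a rational form with divisor $-D$. As $u\to\infty$, the fibers with their induced metrics converge smoothly to the flat torus of the model. See \cite[Theorem 4.14]{CCI} and \cite[Theorems 1.2--1.4]{CCIII}.

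\item[(C2)] Conversely, for any such $(S,D,\Omega)$ and any K\"ahler form $\omega$ on $S$, there is a function $\varphi$ on $S\setminus D$ such that $(\omega+\ddb\varphi,\operatorname{Re}\Omega,\operatorname{Im}\Omega)$ is ALG \cite[Theorem 1.4(1)]{CCIII}.
\end{enumerate}

\begin{table}[h]
\caption{Normal forms.}\label{table}
\renewcommand\arraystretch{1.3}
\begin{tabular}{|c|c|c|l|c|}\hline
$\beta$ & $D$ & $k$ & \hfil$W(x,y)$ & $\fc$\\\hline
$5/6$ & $\mathrm{II}^*$ & $1$ & $y^2-x^3-cx$ & $c^5$\\\hline
$3/4$ & $\mathrm{III}^*$ & $2$ & $y(y+x^2+c)+a_1x$ & $c^3$\\\hline
$2/3$ & $\mathrm{IV}^*$ & $3$ & $xy(x+y+c)+a_1x-a_2y$ & $c^2$\\\hline
\end{tabular}
\end{table}

The polynomials $W$ are the Hamiltonians of the first, second and fourth Painlev\'e equations at a fixed time. The description of such surfaces by root bases and periods goes back to Okamoto and Sakai; see \cite{Sakai}. We give direct proofs of what we need.

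\subsection{Markings and sections}

Since $H^1(D)=0$, the lattice $H_2(X;\ZZ)$ is the orthogonal complement in $\Pic S$ of the components of $D$. Modulo $F$, these components span the primitive sublattice $E_{9-k}$ of $F^\perp/F\cong E_8$. Its complement is $A_{k-1}$. Thus $H_2(X;\ZZ)$ is the affine root lattice $\tilde A_{k-1}$ with the sign reversed, which means $\ZZ F$ when $k=1$. Primitivity also gives $H_1(X;\ZZ)=0$.

As $\omega_1[F]>0$, the affine Weyl group moves $[\omega_1]$ into the closed fundamental chamber. So markings exist.

\begin{lemma}\label{l:sections}
For each marking there are unique sections $O_1,\dots,O_k$ of $S$ with $O_i\cdot\gamma_l=\delta_{il}$. They are disjoint, and they meet distinct components of $D$.
\end{lemma}

\begin{proof}
We use the following observation. The pairings of a vector with the simple roots are even in $\tilde A_1$, and mutually congruent modulo $3$ in $\tilde A_2$. So they are never a permutation of $(1,-1)$ or of $(1,-1,0)$.

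A component of a fiber in $X$ has class $F$ or is a root, and it has positive area. Hence it is a nonnegative combination of the $\gamma_l$. By unimodularity, there is $\ell\in\Pic S$ with $\ell\cdot\gamma_l=\delta_{il}$. As $\ell\cdot F=1$, restriction to the generic fiber gives $\ell=O_i+B$, with $O_i$ a section and $B$ a vertical divisor.

A reducible fiber in $X$ has at most $k$ components, so it has type $\tilde A_1$ or $\tilde A_2$. Both $\ell$ and $O_i$ have degree $1$ on one of its components and degree $0$ on the others. By the observation, applied to $B$, it is the same component. So the part of $B$ in $X$ consists of full fibers, and $O_i\cdot\gamma_l=\delta_{il}$. Two sections with these pairings differ in $\Pic S$ by components of $D$. They are then linearly equivalent on the generic fiber, hence equal.

Let $i\neq l$. If $O_i$ and $O_l$ met the same component of $D$, then $O_i-O_l\in H_2(X;\ZZ)$, contradicting the observation. So the projections of $O_i-O_l$ to the spans of $A_{k-1}$ and $E_{9-k}$ are minuscule weights. Their squares are $-\frac{k-1}k$ and $-\frac{k+1}k$. Hence $(O_i-O_l)^2=-2$. Since sections have square $-1$, we get $O_i\cdot O_l=0$.
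\end{proof}

\subsection{Normal forms}

\begin{lemma}\label{l:normal}
There is an algebraic isomorphism $X\setminus\bigcup O_i\cong\CC^2$ under which $\Omega=dx\wedge dy$ and, after an affine change of $u$, we have $u=W$ as in Table \ref{table}. For $k\geq2$, the section $O_1$ corresponds to the end of the fibers on which $y\to0$. For $k=3$, the section $O_2$ corresponds to the end on which $x\to0$. The construction below determines the number $\fc$ uniquely from $(S,\Omega,O_1,\dots,O_k)$, and
\begin{equation}\label{e:periods}
\Omega[\gamma_i]=2\pi\sq\,a_i\qquad(1\leq i<k).
\end{equation}
\end{lemma}

\begin{proof}
If $k=1$, take the Weierstrass equation with zero section $O_1$. A fiber of type $\mathrm{II}^*$ at infinity forces it to be $y^2=x^3+cx+u$, after an affine change of $u$. The coordinates are unique up to $(x,y)\mapsto(\lambda^2x,\lambda^3y)$.

If $k=2$, contract each $O_i$, and then the three components of the arm of $D$ which it meets. We obtain the Hirzebruch surface $\mathbb F_2$, and $D$ becomes a ruling together with the negative section. Their complement is $\CC^2$, with $x,y$ of weights $1,2$. The function $u$ has weighted degree $4$, and its level curves meet the ruling at the two images of the $O_i$. So we can make its leading part a multiple of $y(y+x^2)$, with the factor $y$ belonging to $O_1$. A unique substitution $(x,y)\mapsto(x+s_0,\,y+s_1x+s_2)$ removes the terms $x^3$, $xy$ and $x^2$. The remaining freedom is $(x,y)\mapsto(\lambda x,\lambda^2y)$.

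If $k=3$, contract each $O_i$, and then the two components of its arm. We obtain $\PP^2$, and $D$ becomes the line at infinity. Now $u$ is a cubic whose level curves meet this line at the three images of the $O_i$. Make its leading part a multiple of $xy(x+y)$, with $y$ belonging to $O_1$ and $x$ to $O_2$. A unique translation removes $x^2$ and $y^2$. The remaining freedom is $(x,y)\mapsto(\lambda x,\lambda y)$.

In each case $\Omega$ is a nowhere vanishing algebraic form on $\CC^2$, so a scaling makes it $dx\wedge dy$. This leaves $\lambda^5=1$, $\lambda^3=1$ or $\lambda^2=1$, respectively. These scalings fix $\fc$.

It remains to prove \eqref{e:periods}. Along any smooth fiber, $xy\to-a_1$ at $O_1$, and $xy\to a_2$ at $O_2$ if $k=3$. So the restriction of $x\,dy$ to the fiber has residue $-a_i$ at $O_i$ for $i<k$. The residues sum to zero, so the one at $O_k$ is also independent of the fiber. Represent $\gamma_i$ by a surface which meets the sections only at the centers of small discs lying in smooth fibers. The form $\Omega$ vanishes on these discs and equals $d(x\,dy)$ outside them. Stokes' theorem and $O_l\cdot\gamma_i=\delta_{il}$ give \eqref{e:periods}.
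\end{proof}

\subsection{Fiberwise translations}

Define a holomorphic vector field $\xi$ on $X$ by $\iota_\xi\Omega=du$. For an entire function $q$, let $T_q$ be the time-one flow of $q(u)\xi$. It translates each smooth fiber $X_u$, preserves $\Omega$, and is isotopic to the identity.

Let $\vartheta$ be the holomorphic $1$-form on $X_u$ with $\vartheta(\xi)=1$. Since $\CC$ is Stein, $H^1(X,\cO)=H^0(\CC,R^1u_*\cO)$. By relative duality \cite[III.12]{BHPV}, we get an isomorphism
\begin{equation}\label{e:H1}
H^1(X,\cO)\cong\cO(\CC),\qquad[\kappa]\longmapsto\Big(u\mapsto\int_{X_u}\kappa\wedge\vartheta\Big).
\end{equation}

\begin{lemma}\label{l:invariant}
If a biholomorphism $\Psi:X\to X'$ preserves $\Omega$ and the markings, then $\fc=\fc'$. In particular, $\fc$ does not depend on the compactification in \textup{(C1)}.
\end{lemma}

\begin{proof}
The map $\Psi$ sends fibers to fibers and covers an affine map of $\CC$. The holomorphic sections $\Psi(O_1\cap X)$ and $O_1'\cap X'$ have the same pairings with $H_2(X';\ZZ)$, and $H^2(X';\ZZ)$ has no torsion. So the line bundle of their difference comes from $H^1(X',\cO)$. By \eqref{e:H1} and Abel's theorem on the smooth fibers, some $T_q$ carries the first section to the second.

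Now $T_q\circ\Psi$ preserves the zero sections and multiplies $\vartheta$ by a constant. In minimal Weierstrass coordinates over $\CC[u]$, it is therefore a constant rescaling. So it is birational, and it extends to an isomorphism $S\to S'$ by relative minimality. It preserves $\Omega$ and the markings, hence the sections $O_i$. Lemma \ref{l:normal} gives $\fc=\fc'$.
\end{proof}

\section{Proof of Torelli uniqueness}\label{s:unique}

The use of translations to obtain a $\partial\bar\partial$-lemma is due to Gross--Wilson \cite{GW} and Hein \cite{Hein}. Chen--Chen \cite[Section 4]{CCIII} proved uniqueness for metrics which are asymptotic to each other and differ by a potential of polynomial growth. Averaging over the fibers removes both assumptions.

\begin{proposition}\label{p:unique}
Let $(\omega,\Omega)$ and $(\omega',\Omega)$ be \textup{ALG} structures on $X$, possibly in unrelated charts, with $[\omega]=[\omega']\in H^2(X;\RR)$. Then $T_q^*\omega'=\omega$ for some entire function $q$.
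\end{proposition}

\begin{proof}
Both structures have the same complex structure, hence the same elliptic fibration. Let $A$ be the common area of the fibers, and write $\omega'-\omega=d\zeta$ with $\zeta$ real. Cartan's formula gives $T_q^*\omega'-\omega'=d\zeta_q$, where $\zeta_q$ is real and
\[
\zeta_q^{0,1}=\int_0^1T_{sq}^*\big(q(u)\,\iota_\xi\omega'\big)\,ds .
\]
On a smooth fiber, $\iota_\xi\omega'\wedge\vartheta=-\omega'$. So \eqref{e:H1} sends $[\zeta_q^{0,1}]$ to $-Aq$. We can therefore choose $q$ so that $(\zeta+\zeta_q)^{0,1}$ is $\bar\partial$-exact. Then
\[
T_q^*\omega'-\omega=\ddb\varphi
\]
for a smooth real function $\varphi$. Put $\theta=T_q^*\omega'+\omega$. Both summands have square $\frac12\Omega\wedge\bar\Omega$, so $\theta\wedge\ddb\varphi=0$. Thus $\varphi$ is harmonic for the K\"ahler form $\theta$.

Let $\underline\varphi(u)=(2A)^{-1}\int_{X_u}\varphi\,\theta$, a locally bounded function on $\CC$. For $\psi\in C_c^\infty(\CC)$,
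\[
2A\int_\CC\underline\varphi\,\ddb\psi=\int_X\varphi\,\theta\wedge\ddb(\psi\circ u)=0 .
\]
So $\underline\varphi$ is harmonic, and $\underline\varphi\circ u$ is pluriharmonic. After subtracting it, we may assume that $\varphi$ has mean zero on every smooth fiber.

Let $\omega_u$ be the flat K\"ahler form of area $A$ on $X_u$. By (C1), $\omega$ and $\omega'$ both restrict to $(1+o(1))\omega_u$ as $u\to\infty$. So does $T_q^*\omega'$, because translations preserve $\omega_u$. Hence $\ddb\varphi|_{X_u}=o(1)\omega_u$. The flat tori $(X_u,\omega_u)$ converge, so Green's formula shows that the oscillation of $\varphi$ on $X_u$ tends to $0$. Thus $\varphi\to0$ at infinity, and $\varphi=0$ by the maximum principle.
\end{proof}

\begin{proof}[Proof of injectivity in Theorem \ref{t:ALG}]
By Lemma \ref{l:invariant}, the map is defined on isomorphism classes. Suppose $X$ and $X'$ have the same periods and the same $\fc$. By Lemma \ref{l:normal}, they can be given the same polynomial $W$. Then $S$ and $S'$ are relatively minimal models of the same pencil. So there is an isomorphism $S\to S'$ preserving $\Omega$ and each $O_i$, and hence the markings. Under this identification $[\omega_1]=[\omega_1']$. Proposition \ref{p:unique} completes the proof, since $T_q$ acts trivially on homology.
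\end{proof}

\section{Results on the period mapping}\label{s:period}

\subsection{The nondegeneracy condition}

We check that the periods of a marked space lie in $\cP_k$. Their sum is $\bw[F]\in(0,\infty)\times\{0\}$. Since $k\leq3$, a nonempty proper partial sum of the $\gamma_i$ equals $\gamma_1$ or $F-\gamma_1$, after reordering the marking.

Suppose $\Omega$ vanishes on this class. Then $a_1=0$ by \eqref{e:periods}, so $y$ divides $W$. The closure of $\{y=0\}$ is a fiber component which meets only $O_1$, so its class is $\gamma_1$. The rest of that fiber has class $F-\gamma_1$. Both have positive $\omega_1$-area, so the period of the partial sum is nonzero.

\subsection{Proofs of Theorems \ref{t:ALG} and \ref{t:quadratic}}

\begin{proof}[Proof of surjectivity in Theorem \ref{t:ALG}]
Write a point of $\cP_k$ as $(w_i,z_i)_{i\leq k}$, with $w_i\geq0$ and $z_i\in\CC$. Given $\fc$, choose $c$ as in Table \ref{table}, and put $a_i=z_i/(2\pi\sq)$.

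Resolve the pencil $W=u$ by reversing the contractions in Lemma \ref{l:normal}, or use the Weierstrass model if $k=1$. This gives a rational elliptic surface $S$ with a fiber $D$ of the required type and disjoint sections $O_i$. The form $\Omega=dx\wedge dy$ has divisor $-D$.

The complement of $D\cup\bigcup O_i$ is $\CC^2$, so the components of $D$ and the $O_i$ form a basis of $\Pic S$. The dual basis vectors $\gamma_i$ belonging to the $O_i$ form a basis of $H_2(S\setminus D;\ZZ)$, and their sum is $F$. Their intersection numbers do not depend on the coefficients of $W$, so they are those of a marking. The proof of \eqref{e:periods} gives $\Omega[\gamma_i]=z_i$.

Put $\kappa=\sum w_iO_i$. A fiber component $\Gamma\subset S\setminus D$ has class $\sum(\Gamma\cdot O_i)\gamma_i$, which is a nonempty partial sum of the $\gamma_i$. As $\Omega[\Gamma]=0$, the definition of $\cP_k$ gives $\kappa\cdot\Gamma>0$.

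The intersection form on the components of $D$ has kernel $\RR F$, and $\kappa\cdot F>0$. So adding a real combination of these components makes $\kappa$ positive on each of them. The class is now relatively ample, and adding a large multiple of $F$ makes it K\"ahler. Neither change affects $\kappa\cdot\gamma_i=w_i$. Then (C2) gives a marked ALG gravitational instanton with the prescribed invariants.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:quadratic}]
By Theorem \ref{t:main}, $X$ has finite energy. Since its growth is quadratic, it is ALG or ALG$^*$ after a hyperk\"ahler rotation. The models with asymptotic cone $\RR^2$ do not occur \cite{CCIII,CVZ2}, and $\nu\leq4$ in the ALG$^*$ case \cite{CV}. If $X$ is ALG with $\beta>\frac12$, apply Theorem \ref{t:ALG}.

Otherwise $X$ has order $2$ in a suitable chart \cite{CCII,CVZ2}. By the uniform coordinate theorems of \cite{CV}, it is isomorphic to a member of some $\cM_{\beta,\tau,L}$ or $\cM_{\nu,\kappa_0,L}$. On these sets the periods are admissible, and they determine the structure up to a diffeomorphism acting trivially on $H^2$ \cite[Theorems 1.5, 1.7, 1.10, 1.12]{CVZ}. Every admissible triple occurs by \cite[Theorem 1.7]{CVZ} and \cite[Theorem 3.13]{LL}; see also \cite[Theorem 1.1]{Cao}.
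\end{proof}

\subsection{Closing remarks}

We do not classify the complete hyperk\"ahler $4$-manifolds of infinite energy. By Theorem \ref{t:main}, they all have at least cubic volume growth. Letting $T\to\infty$ and then $T'\to\infty$ in Lemma \ref{l:Duhamel} shows that they also satisfy
\[
\int_XG(p,y)\,|\Rm|^2(y)\dvol(y)<\infty .
\]
This is an intrinsic analogue of the summability condition on the centers in \cite{AKL}.

\begin{thebibliography}{99}

\bibitem{AH} L. Ambrosio and S. Honda, \emph{Local spectral convergence in $RCD^*(K,N)$ spaces}, Nonlinear Anal. 177 (2018).

\bibitem{AHT} L. Ambrosio, S. Honda and D. Tewodrose, \emph{Short-time behavior of the heat kernel and Weyl's law on $RCD^*(K,N)$ spaces}, Ann. Global Anal. Geom. 53 (2018).

\bibitem{AKL} M. Anderson, P. Kronheimer and C. LeBrun, \emph{Complete Ricci-flat K\"ahler manifolds of infinite topological type}, Comm. Math. Phys. 125 (1989).

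\bibitem{BHPV} W. Barth, K. Hulek, C. Peters and A. Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.

\bibitem{BCCL} L. Brown, R. Carlitz, D. Creamer and C. Lee, \emph{Propagation functions in pseudoparticle fields}, Phys. Rev. D 17 (1978).

\bibitem{Cao} S. Cao, \emph{Periods, isomonodromy, and modularity of ALG/ALG$^*$ gravitational instantons}, arXiv:2611.25623.

\bibitem{CC96} J. Cheeger and T. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996).

\bibitem{CC97} J. Cheeger and T. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. 46 (1997).

\bibitem{CCT} J. Cheeger, T. Colding and G. Tian, \emph{On the singularities of spaces with bounded Ricci curvature}, Geom. Funct. Anal. 12 (2002).

\bibitem{CN} J. Cheeger and A. Naber, \emph{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. 182 (2015).

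\bibitem{ChY} J. Cheeger and S.-T. Yau, \emph{A lower bound for the heat kernel}, Comm. Pure Appl. Math. 34 (1981).

\bibitem{CCI} G. Chen and X. Chen, \emph{Gravitational instantons with faster than quadratic curvature decay (I)}, Acta Math. 227 (2021).

\bibitem{CCII} G. Chen and X. Chen, \emph{Gravitational instantons with faster than quadratic curvature decay (II)}, J. Reine Angew. Math. 756 (2019).

\bibitem{CCIII} G. Chen and X. Chen, \emph{Gravitational instantons with faster than quadratic curvature decay (III)}, Math. Ann. 380 (2021); arXiv:1603.08465.

\bibitem{CV} G. Chen and J. Viaclovsky, \emph{Gravitational instantons with quadratic volume growth}, J. Lond. Math. Soc. 109 (2024); arXiv:2110.06498.

\bibitem{CVZ} G. Chen, J. Viaclovsky and R. Zhang, \emph{Torelli-type theorems for gravitational instantons with quadratic volume growth}, Duke Math. J. 173 (2024); arXiv:2112.07504.

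\bibitem{CVZ2} G. Chen, J. Viaclovsky and R. Zhang, \emph{Hodge theory on ALG$^*$ manifolds}, J. Reine Angew. Math. 799 (2023).

\bibitem{CY} S.-Y. Cheng and S.-T. Yau, \emph{Differential equations on Riemannian manifolds and their geometric applications}, Comm. Pure Appl. Math. 28 (1975).

\bibitem{CJL} T. Collins, A. Jacob and Y.-S. Lin, \emph{The Torelli theorem for $ALH^*$ gravitational instantons}, arXiv:2111.09260.

\bibitem{Gig} N. Gigli, \emph{The splitting theorem in non-smooth context}, arXiv:1302.5555.

\bibitem{Gil} P. Gilkey, \emph{Invariance theory, the heat equation, and the Atiyah--Singer index theorem}, 2nd ed., CRC Press, 1995.

\bibitem{GW} M. Gross and P. M. H. Wilson, \emph{Large complex structure limits of K3 surfaces}, J. Differential Geom. 55 (2000).

\bibitem{Hat} K. Hattori, \emph{The volume growth of hyper-K\"ahler manifolds of type $A_\infty$}, J. Geom. Anal. 21 (2011).

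\bibitem{HP} S. Hawking and C. Pope, \emph{Symmetry breaking by instantons in supergravity}, Nuclear Phys. B 146 (1978).

\bibitem{Hein} H.-J. Hein, \emph{Gravitational instantons from rational elliptic surfaces}, J. Amer. Math. Soc. 25 (2012).

\bibitem{KW} V. Kapovitch and B. Wilking, \emph{Structure of fundamental groups of manifolds with Ricci curvature bounded below}, arXiv:1105.5955.

\bibitem{Kr} P. Kronheimer, \emph{A Torelli-type theorem for gravitational instantons}, J. Differential Geom. 29 (1989).

\bibitem{LL} T.-J. Lee and Y.-S. Lin, \emph{Period domains for gravitational instantons}, arXiv:2208.13083.

\bibitem{LY} P. Li and S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. 156 (1986).

\bibitem{MS} H. McKean and I. Singer, \emph{Curvature and the eigenvalues of the Laplacian}, J. Differential Geom. 1 (1967).

\bibitem{Min} V. Minerbe, \emph{Rigidity for multi-Taub-NUT metrics}, J. Reine Angew. Math. 656 (2011).

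\bibitem{Oz} T. Ozuch, \emph{Energy and topology of Ricci-flat 4-manifolds}, arXiv:2611.33132.

\bibitem{Sakai} H. Sakai, \emph{Rational surfaces associated with affine root systems and geometry of the Painlev\'e equations}, Comm. Math. Phys. 220 (2001).

\bibitem{SC} L. Saloff-Coste, \emph{Uniformly elliptic operators on Riemannian manifolds}, J. Differential Geom. 36 (1992).

\bibitem{SZ} S. Sun and R. Zhang, \emph{Collapsing geometry of hyperk\"ahler 4-manifolds and applications}, Acta Math. 233 (2024); arXiv:2108.12991.

\end{thebibliography}

\end{document}
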